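\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\def\re{\mathbb R}
\def\co{\mathbb C}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Homogeneous solutions in dimension four]{Failure of quadratic rigidity for homogeneous solutions in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An explicit nonquadratic function, homogeneous of degree 2 and real analytic on $\re^4\setminus\{0\}$, is shown to solve a real analytic uniformly elliptic equation $F(D^2u)=0$. This disproves the rigidity theorem of Nadirashvili--Vl\u{a}du\c{t} that underlies the four dimensional regularity and Liouville theorems for the special Lagrangian equation. The least dimension in which such solutions occur is therefore four, not five.
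\end{abstract}
\maketitle

\section{Introduction}

This note concerns degree 2 homogeneous solutions of the fully nonlinear equation
\begin{equation}
F(D^2u)=0, \label{EF}
\end{equation}
where $F$ is smooth on the space $\sym(n)$ of symmetric matrices and uniformly elliptic, that is, $C^{-1}I\leq DF\leq CI$. For the special Lagrangian equation
\begin{equation}
\sum_{i=1}^n\arctan\lambda_i(D^2u)=\Theta, \label{EsLag}
\end{equation}
such solutions are the potentials of tangent cones. Their rigidity governs both the regularity of $C^{1,1}$ solutions and the Liouville property of semiconvex entire solutions \cite{Y}.

The accepted picture has been the following. Degree 2 homogeneous solutions of \eqref{EF} are quadratic in dimension three, by Alexandrov \cite{A} and Han--Nadirashvili--Yuan \cite{HNY}. They need not be quadratic in dimension five, by Nadirashvili--Tkachev--Vl\u{a}du\c{t} \cite{NTV}. In the remaining dimension, Nadirashvili--Vl\u{a}du\c{t} \cite[Theorem 1]{NV2} state that every degree 2 homogeneous solution which is real analytic on $\re^4\setminus\{0\}$ is a quadratic polynomial. We show that this last statement is false.

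\begin{theorem}\label{main}
Identify $\re^4$ with $\co^2$. For every sufficiently small $\varepsilon>0$ there is a real analytic, uniformly elliptic $F$ on $\sym(4)$ such that
\begin{equation}
u(z)=\frac{|z_1|^4}{|z|^2}+2\varepsilon\,\frac{\Rea\left[z_1^2z_2^2(\bar z_1+\bar z_2)\right]}{|z|^3} \label{Eu}
\end{equation}
solves \eqref{EF} on $\re^4\setminus\{0\}$, and on all of $\re^4$ in the viscosity sense. The function $u$ is homogeneous of degree 2, real analytic away from the origin, and not a quadratic polynomial.
\end{theorem}

This determines the dimension in which rigidity first fails.

\begin{corollary}\label{sharp}
The least $n$ for which some smooth uniformly elliptic equation \eqref{EF} has a smooth, nonquadratic, degree 2 homogeneous solution on $\re^n\setminus\{0\}$ is $n=4$. The same is true with smooth replaced by real analytic.
\end{corollary}

Another consequence is the failure of the Liouville property for smooth solutions with bounded Hessian.

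\begin{theorem}\label{entire}
There is a smooth uniformly elliptic equation \eqref{EF} on $\re^4$ with a smooth entire solution that has bounded Hessian and is not a quadratic polynomial.
\end{theorem}

As in the work of Nadirashvili--Vl\u{a}du\c{t} \cite{NV1}, the equation is built from the function. What must be checked is that differences of Hessians of $u$ are uniformly indefinite. The examples in \cite{NV1,NTV}, and their recent extension to Jordan algebras by Chu \cite{Ch}, have the form $P_3(x)/|x|$ for a highly symmetric cubic $P_3$ in at least five variables. Our example has a different origin.

The first term $v=|z_1|^4/|z|^2$ of \eqref{Eu} is, up to a factor and a quadratic form, the square of the component $(|z_1|^2-|z_2|^2)/|z|$ of the Lawson--Osserman map \cite{LO}. It is the upper envelope of the forms
\[
2t|z_1|^2-t^2|z|^2,\qquad 0\leq t\leq1,
\]
and its Hessian differs from that of the touching form by a matrix of rank at most one. Any two of these forms differ by a form of signature $(2,2)$, which a rank one term cannot make semidefinite. This is where four dimensions are used.

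Still, $v$ is not a solution. It is nonnegative and vanishes together with its Hessian on the axis $\{z_1=0\}$, against the strong maximum principle. The other axis has the same defect. The second term of \eqref{Eu} repairs both axes by a saddle which turns as one goes around the axis. After stretching $z_1$, the model near $\{z_1=0\}$ is
\begin{equation}
m=\frac{|z_1|^4}{|z_2|^2}+2\,\frac{\Rea(z_1^2z_2)}{|z_2|}. \label{Em}
\end{equation}
For $z_1\neq0$ it satisfies the degenerate elliptic equation
\begin{equation}
3\left(m_{2\bar2}-\frac{|m_{12}|^2}{m_{1\bar1}}\right)+\left(m_{2\bar2}-\frac{|m_{1\bar2}|^2}{m_{1\bar1}}\right)=-1, \label{Eschur}
\end{equation}
and this structure reduces the verification to a short computation by hand.

Theorem \ref{main} bears on the special Lagrangian equation. Ogden--Yuan \cite{OY} proved, through a constant rank theorem, that smooth degree 2 homogeneous solutions of \eqref{EsLag} with $\arctan\lambda_{\min}>(\Theta-\pi)/n$ are quadratic. Bhattacharya--Orriols--Skorobogatova \cite{BOS} constructed a nonquadratic one with $n=5$ and $\Theta=0$. These two results are unaffected. However, as far as we know, \cite{NV2} is the only source for unconditional rigidity for \eqref{EsLag} when $n=4$. That rigidity is used for the four dimensional semiconvex Liouville theorem noted in \cite[Section 1]{OY}, and it is needed for the bound $n-5$ on the dimension of the singular set in \cite{BOS}. We do not disprove these statements, since our $F$ is not claimed to be a function of the eigenvalues. What we show is that they cannot be obtained from a rigidity theorem for general uniformly elliptic equations. Whether $\co^4$ contains a nonflat graphical special Lagrangian cone should be regarded as open.

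In the appendix, we point out a case which the argument of \cite{NV2} does not exclude.

\section{Proof of Theorem \ref{main} and Corollary \ref{sharp}}

We write $\langle\zeta,\eta\rangle=\Rea(\zeta_1\bar\eta_1+\zeta_2\bar\eta_2)$. To a real function $g$ and a point $z$ we attach the real quadratic form
\begin{equation}
Q^g_z(\zeta)=\frac12D^2g(z)(\zeta,\zeta)=\sum_{j,k}g_{j\bar k}\zeta_j\bar\zeta_k+\Rea\sum_{j,k}g_{jk}\zeta_j\zeta_k, \label{EQ}
\end{equation}
where subscripts on $g$ are complex derivatives. A dot denotes the derivative in $z$ along a vector $\dot z$, with $\zeta$ held fixed. Call $g$ \emph{hyperbolic} on a hypersurface $S$ if
\begin{align}
&z,z'\in S\ \text{ and }\ Q^g_z\geq Q^g_{z'}&&\Longrightarrow\quad z=z', \label{H1}\\
&z\in S,\ \dot z\in T_zS\ \text{ and }\ \dot Q^g_z\geq0&&\Longrightarrow\quad \dot z=0. \label{H2}
\end{align}
These conditions are preserved when we add a quadratic form to $g$, multiply $g$ by a positive constant, or apply an invertible linear change of variables to $g$ and $S$.

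Our main task is to show that $u$ is hyperbolic on $\mathbb S^3$. To treat all distances from an axis at once, we set, for $0\leq\sigma\leq1$,
\begin{gather*}
N_\sigma=\sigma^2|z_1|^2+|z_2|^2,\qquad S_\sigma=\{N_\sigma=1\},\\
v_\sigma=\frac{|z_1|^4}{N_\sigma},\qquad p_\sigma=\frac{2\Rea\left[z_1^2z_2^2(\sigma\bar z_1+\bar z_2)\right]}{N_\sigma^{3/2}}.
\end{gather*}
Both functions are smooth in $(\sigma,z)$ where $N_\sigma>0$, and homogeneous of degree 2 in $z$. The function $v_\sigma$ is even and $p_\sigma$ is odd. For $\sigma>0$,
\begin{equation}
\sigma^{-4}u(\sigma z_1,z_2)=v_\sigma(z)+\frac{\varepsilon}{\sigma^2}\,p_\sigma(z). \label{Escale}
\end{equation}

The first lemma handles points away from the axes.

\begin{lemma}\label{outer}
Let $0\leq\sigma\leq1$ and $z,z'\in S_\sigma$. Write $Q=Q^{v_\sigma}$ and $P=Q^{p_\sigma}$.
\begin{enumerate}
\item[(i)] If $Q_z\geq Q_{z'}$, then $|z_1|=|z_1'|$. If moreover $z_1z_2\neq0$, then $z'=\pm z$.
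\item[(ii)] If $z_1z_2\neq0$ and $\dot Q_z+\alpha P_z\geq0$ for some $\dot z\in T_zS_\sigma$ and $\alpha\in\re$, then $\alpha=0$ and $\dot z=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=|z_1|^2$, so that $|z_2|^2=1-\sigma^2t$, and let
\[
h(\zeta)=|\zeta_1|^2-tN_\sigma(\zeta)=|z_2|^2|\zeta_1|^2-|z_1|^2|\zeta_2|^2,\qquad \nu=\left(|z_2|^2z_1,\,-|z_1|^2z_2\right).
\]
Then $v_\sigma(\zeta)=2t|\zeta_1|^2-t^2N_\sigma(\zeta)+h(\zeta)^2/N_\sigma(\zeta)$. Since $h(z)=0$ and $Dh(z)=2\nu$, we get
\begin{equation}
Q_z(\zeta)=2t|\zeta_1|^2-t^2N_\sigma(\zeta)+4\langle\nu,\zeta\rangle^2. \label{Erankone}
\end{equation}
The real subspace $\nu^\perp$ has dimension at least three. Hence it contains nonzero vectors of both forms $(\zeta_1,0)$ and $(0,\zeta_2)$.

(i) Let $t',\nu'$ correspond to $z'$. For $\zeta\in\nu^\perp$, the hypothesis and \eqref{Erankone} give
\[
(t-t')\left[\left(2-\sigma^2(t+t')\right)|\zeta_1|^2-(t+t')|\zeta_2|^2\right]\geq4\langle\nu',\zeta\rangle^2\geq0.
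\]
If $t\neq t'$, then $2-\sigma^2(t+t')$ and $t+t'$ are both positive, so the left side changes sign on $\nu^\perp$. Thus $t=t'$. Now $|\nu|=|\nu'|$, and $\langle\nu,\zeta\rangle^2\geq\langle\nu',\zeta\rangle^2$ for all $\zeta$. Hence $\nu'=\pm\nu$, which means $z'=\pm z$ when $z_1z_2\neq0$.

(ii) Differentiating \eqref{Erankone} along $S_\sigma$, we find
\begin{equation}
\dot Q_z(\zeta)=2\dot t\,h(\zeta)+8\langle\nu,\zeta\rangle\langle\dot\nu,\zeta\rangle. \label{Edot}
\end{equation}
This form vanishes on the complex line $\co z$, because $h$ and $\langle\nu,\cdot\rangle$ do. Moreover $z$ lies in its kernel, because $D^2v_\sigma$ is homogeneous of degree 0.

Write $p=p_\sigma=2\Rea U$, where $U=z_1^2z_2^2(\sigma\bar z_1+\bar z_2)N_\sigma^{-3/2}$. We have $U(re^{i\phi}z)=r^2e^{3i\phi}U(z)$ for $r>0$. Two derivatives in $\phi$ give $-9p(z)=2P_z(iz)-2p(z)$. Together with Euler's identity, this yields
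\[
P_z(z)=p(z),\qquad P_z(iz)=-\frac72\,p(z),\qquad D^2p(z)\,z=Dp(z).
\]
Suppose $\alpha\neq0$. Evaluating the nonnegative form $\dot Q_z+\alpha P_z$ at $z$ and at $iz$ gives $p(z)=0$. The form then vanishes at $z$, so $z$ lies in its kernel, and therefore $Dp(z)=0$. In particular $0=\langle Dp(z),iz\rangle=-6\Ima U(z)$. Thus $U(z)=0$, that is, $\sigma z_1+z_2=0$. But at such a point
\[
\langle Dp(z),\zeta\rangle=2\Rea\left[z_1^2z_2^2(\sigma\bar\zeta_1+\bar\zeta_2)\right],
\]
which is not identically zero. This contradiction shows $\alpha=0$.

Now \eqref{Edot} gives $\dot t\,h\geq0$ on $\nu^\perp$, where $h$ changes sign. So $\dot t=0$. As $|\nu|$ depends only on $t$, we have $\langle\nu,\dot\nu\rangle=0$, and then
\[
0\leq\dot Q_z(\nu-\dot\nu)=-8|\nu|^2|\dot\nu|^2.
\]
Hence $0=\dot\nu=(|z_2|^2\dot z_1,-|z_1|^2\dot z_2)$, and $\dot z=0$.
\end{proof}

The second lemma handles points at distance of order $\sqrt\varepsilon$ from an axis, where the two terms of $u$ compete.

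\begin{lemma}\label{inner}
For every $c>0$, the function $v_0+cp_0$ is hyperbolic on $S_0=\{|z_2|=1\}$.
\end{lemma}

\begin{proof}
Replacing $z_1$ by $\sqrt c\,z_1$ and dividing by $c^2$, we may assume $c=1$. The function is then $m$ in \eqref{Em}, and we write $Q=Q^m$. On $S_0$ put
\[
t=|z_1|^2,\qquad W=z_1^2z_2=a+ib,\qquad\text{so that }a^2+b^2=t^2.
\]
Differentiating
\[
m=z_1^2\bar z_1^2\,z_2^{-1}\bar z_2^{-1}+z_1^2\,z_2^{1/2}\bar z_2^{-1/2}+\bar z_1^2\,z_2^{-1/2}\bar z_2^{1/2}
\]
and then setting $|z_2|=1$, we obtain
\begin{equation}
\begin{aligned}
m_{1\bar1}&=4t, & m_{11}&=2z_2(1+\overline W),\\
m_{1\bar2}&=-z_1z_2^2(1+2\overline W),\qquad & m_{12}&=z_1(1-2\overline W),\\
m_{2\bar2}&=t^2-\frac a2, & m_{22}&=\bar z_2^{\,2}\left(2t^2+\frac a2-ib\right).
\end{aligned} \label{Etable}
\end{equation}
In particular, the trace of $Q_z$ depends only on $(t,a)$.

\smallskip
Step 1: The map $z\mapsto Q_z$ is an injective immersion of $S_0$.

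By \eqref{Etable}, $t$ and $a$ are polynomials in the coefficients of $Q_z$. Also
\[
m_{22}\,m_{1\bar2}\,\overline{m_{12}}=-t\left(2t^2+\frac a2-ib\right)\left(1-4t^2-4ib\right),
\]
whose imaginary part is $tb\,(1+2a+4t^2)$. Since $1+2a+4t^2\geq1-2t+4t^2>0$, the number $W$ is a smooth function of $Q_z$ on $\{t>0\}$. There we recover $z$ smoothly from $Q_z$ as follows. If $W\neq1/2$, then $m_{12}$ gives $z_1$, and $z_2=W/z_1^2$. If $W$ is near $1/2$, then $m_{11}$ gives $z_2$, and $m_{1\bar2}$ gives $z_1$. Finally, where $t=0$ we have $z=(0,m_{11}/2)$ and $\dot z=(\dot m_{12},\dot m_{11}/2)$.

\smallskip
Step 2: Quantities which are monotone in $Q_z$.

Let $B_+=m_{12}$ and $B_-=m_{1\bar2}$, so that $|B_\pm|^2=t(1+4t^2\mp4a)$. For $\xi\in\co$, averaging \eqref{EQ} over two circles gives
\[
q_z^\pm(\xi):=\frac1{2\pi}\int_0^{2\pi}Q_z\left(e^{i\phi}\xi,e^{\mp i\phi}\right)d\phi=4t|\xi|^2+2\Rea(B_\pm\xi)+t^2-\frac a2.
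\]
If $t=0$, then $q^\pm_z\equiv0$. If $t>0$, then
\begin{equation}
q_z^\pm(\xi)=4t|\xi-\xi_\pm|^2+\mu_\pm,\qquad \xi_\pm=-\frac{\overline{B_\pm}}{4t}, \label{Esquare}
\end{equation}
where
\begin{equation}
\mu_+=-\frac14+\frac a2,\qquad\mu_-=-\frac14-\frac{3a}2,\qquad|\xi_-|^2-|\xi_+|^2=\frac a{2t}. \label{Emu}
\end{equation}
The relation $3\mu_++\mu_-=-1$ is equation \eqref{Eschur}. We also use
\[
\ell(t,a):=\min_{|\zeta_2|=1}Q_z(0,\zeta_2)=m_{2\bar2}-|m_{22}|=t^2-\frac a2-\sqrt{\left(2t^2+\frac a2\right)^2+t^2-a^2}.
\]
This function is smooth near $\{t>0,\ a=0\}$. From $\ell(t,0)=t^2-t\sqrt{4t^2+1}$ we see that
\begin{equation}
\partial_t\ell(t,0)<0\quad\text{for }t>0. \label{Eell}
\end{equation}

\smallskip
Step 3: Proof of \eqref{H1}.

Let $Q_z\geq Q_{z'}$, and mark the quantities at $z'$ by primes. Then $q_z^\pm\geq q_{z'}^\pm$, and in particular $t\geq t'$. We claim that $(t,a)=(t',a')$.

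This is clear if $t=0$. If $t>0=t'$, then $\mu_\pm\geq0$, contrary to $3\mu_++\mu_-=-1$. So assume $t'>0$. Then $\mu_\pm\geq\mu_\pm'$, and \eqref{Emu} forces $a=a'$ and $\mu_\pm=\mu_\pm'$. Consequently
\[
q^\pm_{z'}(\xi_\pm)\leq q^\pm_z(\xi_\pm)=\mu'_\pm,
\]
so $\xi_\pm=\xi'_\pm$. By \eqref{Emu} again, $a/t=a/t'$. If $t>t'$, then $a=a'=0$, and $\ell(t,0)\geq\ell(t',0)$ contradicts \eqref{Eell}. The claim follows.

The form $Q_z-Q_{z'}$ is now nonnegative and trace free, hence zero. By Step 1, $z=z'$.

\smallskip
Step 4: Proof of \eqref{H2}.

Let $\dot Q_z\geq0$. We claim that $\dot t=\dot a=0$. This is automatic if $z_1=0$. If $t>0$, then \eqref{Esquare} gives, for all $\xi$,
\[
0\leq\dot q_z^\pm(\xi)=4\dot t\,|\xi-\xi_\pm|^2-8t\Rea\left[\overline{(\xi-\xi_\pm)}\,\dot\xi_\pm\right]+\dot\mu_\pm.
\]
Hence $\dot t\geq0$ and $\dot\mu_\pm\geq0$. By \eqref{Emu}, $\dot a=0$ and $\dot\mu_\pm=0$. The linear term must then vanish, so $\dot\xi_\pm=0$, and \eqref{Emu} gives $a\dot t=0$. If $\dot t>0$, then $a=\dot a=0$, and $\dot\ell<0$ by \eqref{Eell}. This is impossible, since
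\[
\dot\ell\geq\dot m_{2\bar2}-|\dot m_{22}|=\min_{|\zeta_2|=1}\dot Q_z(0,\zeta_2)\geq0.
\]
The claim follows. Thus $\dot Q_z$ is nonnegative and trace free, hence zero. By Step 1, $\dot z=0$.
\end{proof}

The third lemma produces the equation. The principle is due to Nadirashvili--Vl\u{a}du\c{t} \cite{NV1}. We include a proof, in a form which gives an analytic operator.

\begin{lemma}\label{operator}
Let $u$ be real analytic on $\re^4\setminus\{0\}$, homogeneous of degree 2, and hyperbolic on $\mathbb S^3$. Then $F(D^2u)=0$ on $\re^4\setminus\{0\}$ for some real analytic, uniformly elliptic $F$ on $\sym(4)$.
\end{lemma}

\begin{proof}
By \eqref{H1} and \eqref{H2}, $\Sigma=D^2u(\mathbb S^3)$ is a compact embedded analytic submanifold of $\sym(4)$, all of whose nonzero secant and tangent vectors are indefinite matrices. The unit secant and unit tangent vectors together form a compact set. Consider the Pucci operator
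\[
\mathcal M(X)=\max_{\Lambda^{-1}I\leq A\leq\Lambda I}\tr(AX)=\Lambda\tr X^+-\Lambda^{-1}\tr X^-.
\]
For all large $\Lambda$, compactness gives
\begin{equation}
\mathcal M(H-H')\geq|H-H'|\quad\text{for }H,H'\in\Sigma. \label{Epucci}
\end{equation}

Step 1: An operator near $\Sigma$.

The subspace $T_H\Sigma$ misses the compact convex set $\{X\geq0:\tr X=1\}$. By separation, there is a positive definite matrix orthogonal to $T_H\Sigma$. A partition of unity gives a smooth normal field $A(H)>0$ along $\Sigma$. With $\pi$ the nearest point projection onto $\Sigma$, set
\[
F_0(M)=\tr\left[A(\pi M)(M-\pi M)\right].
\]
Then $F_0=0$ and $DF_0=A$ on $\Sigma$. Fix $\Lambda$ large and $r>0$ small, so that \eqref{Epucci} holds and $\Lambda^{-1}I\leq DF_0\leq\Lambda I$ within distance $2r$ of $\Sigma$. Let $K$ be the closed $\delta$-neighborhood of $\Sigma$. For small $\delta<r$,
\begin{equation}
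F_0(M)-F_0(M')\leq\mathcal M(M-M')\quad\text{for }M,M'\in K. \label{Ecompat}
\end{equation}
Indeed, for $|M-M'|\leq r$ this is the mean value theorem. For $|M-M'|\geq r$, the left side is $O(\delta)$, while the right side is at least $r-O(\delta)$ by \eqref{Epucci}.

\smallskip
Step 2: A smooth global operator.

Define
\[
F_1(M)=\min_{M'\in K}\left[F_0(M')+\mathcal M(M-M')\right].
\]
By \eqref{Ecompat}, $F_1=F_0$ on $K$. Since $\mathcal M$ is subadditive, $F_1(M+X)-F_1(M)\leq\mathcal M(X)$ for all $M$ and $X$. So $F_1$ is Lipschitz, with $\Lambda^{-1}I\leq DF_1\leq\Lambda I$ almost everywhere. Its mollifications $F_1^\rho$ obey the same bounds and converge uniformly to $F_1$. Take a smooth cutoff $0\leq\chi\leq1$, supported in the interior of $K$ and equal to 1 near $\Sigma$, and put $F_2=\chi F_1+(1-\chi)F_1^\rho$. Then $F_2$ is smooth and vanishes on $\Sigma$, and
\[
DF_2=\chi\,DF_1+(1-\chi)\,DF_1^\rho+(F_1-F_1^\rho)\,D\chi.
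\]
Thus $F_2$ is uniformly elliptic for small $\rho$.

\smallskip
Step 3: An analytic operator.

By Cartan \cite{Ca}, a closed analytic submanifold of Euclidean space is the zero set of a global analytic function, and its ideal at each point is generated by global analytic functions vanishing on it. As $\Sigma$ is compact, there are analytic functions $h_1,\dots,h_k$ on $\sym(4)$ whose common zero set is $\Sigma$ and whose gradients span each normal space of $\Sigma$. Taylor's formula and a partition of unity give $F_2=\sum c_ih_i$ with smooth $c_i$.

By Whitney's approximation theorem \cite{W}, there are analytic $\tilde c_i$ with $|\tilde c_i-c_i|+|D\tilde c_i-Dc_i|$ below any prescribed positive continuous function on $\sym(4)$. We can therefore arrange that $F=\sum\tilde c_ih_i$ has $\sup|DF-DF_2|$ as small as we wish. This $F$ is analytic, uniformly elliptic, and zero on $\Sigma$.
\end{proof}

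We now join the two regimes by compactness.

\begin{proof}[Proof of Theorem \ref{main}]
We claim that $u$ is hyperbolic on $\mathbb S^3$ for all small $\varepsilon>0$. Suppose this fails along a sequence $\varepsilon_j\to0$. After passing to a subsequence, either \eqref{H1} fails for every $j$ at distinct points $x^j,x'^j\in\mathbb S^3$, or \eqref{H2} fails for every $j$ at a point $x^j$. In the second case we set $x'^j=x^j$. Since
\[
u(z_2,z_1)=u(z_1,z_2)+|z_2|^2-|z_1|^2,
\]
we may exchange the coordinates if necessary and assume $|x^j_2|^2\geq1/2$. Let
\[
\sigma_j=\max\left\{|x_1^j|,\,|x_1'^j|,\,\sqrt{\varepsilon_j}\right\}\in(0,1],\qquad c_j=\frac{\varepsilon_j}{\sigma_j^2}\in(0,1].
\]
By \eqref{Escale}, the same failure occurs for $g_j=v_{\sigma_j}+c_jp_{\sigma_j}$ on $S_{\sigma_j}$, at the points
\[
z^j=(x_1^j/\sigma_j,\,x_2^j),\qquad z'^j=(x_1'^j/\sigma_j,\,x_2'^j).
\]
These points are bounded. So we may assume $(\sigma_j,c_j,z^j,z'^j)\to(\sigma,c,z,z')$, with $z,z'\in S_\sigma$. Then $g_j\to g=v_\sigma+cp_\sigma$ with all derivatives, locally uniformly on $\{N_\sigma>0\}$, and $Q^g_z\geq Q^g_{z'}$.

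If $c>0$, then $\sigma=0$, and Lemma \ref{inner} gives $z'=z$. If $c=0$, then $\sigma_j>\sqrt{\varepsilon_j}$ for large $j$, so $\max\{|z_1|,|z_1'|\}=1$. Lemma \ref{outer}(i) gives $|z_1|=1$. As $|z_2|^2\geq1/2$, we have $z_1z_2\neq0$, and hence $z'=\pm z$. Two cases remain.

\smallskip
Case $z'=z$: If \eqref{H1} fails, divide the inequality $Q^{g_j}_{z^j}-Q^{g_j}_{z'^j}\geq0$ by $|z^j-z'^j|$. If \eqref{H2} fails, normalize the offending tangent vector. In either situation a subsequence yields a unit vector $\dot z\in T_zS_\sigma$ with $\dot Q^g_z\geq0$. This contradicts Lemma \ref{inner} if $c>0$, and Lemma \ref{outer}(ii) if $c=0$.

\smallskip
Case $z'=-z$: Here $c=0$, and it is \eqref{H1} that fails. Put $y^j=-z'^j$, so that $y^j\in S_{\sigma_j}$ and $y^j\to z$. Because $v_{\sigma_j}$ is even and $p_{\sigma_j}$ is odd, the inequality $Q^{g_j}_{z^j}\geq Q^{g_j}_{z'^j}$ reads
\[
Q^{v_{\sigma_j}}_{z^j}-Q^{v_{\sigma_j}}_{y^j}+c_j\left(Q^{p_{\sigma_j}}_{z^j}+Q^{p_{\sigma_j}}_{y^j}\right)\geq0.
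\]
Divide by $|z^j-y^j|+2c_j>0$ and pass to a subsequence. We obtain $\dot z\in T_zS_\sigma$ and $\alpha\geq0$ with
\[
\dot Q^{v_\sigma}_z+\alpha\,Q^{p_\sigma}_z\geq0,\qquad|\dot z|+\alpha=1.
\]
This contradicts Lemma \ref{outer}(ii), and the claim is proved.

\smallskip
Lemma \ref{operator} now provides $F$. The function $u$ is not quadratic, since $D^2u$ is injective on $\mathbb S^3$.

It remains to check the viscosity inequalities at the origin, where $u(0)=0$. Suppose a $C^2$ function touches $u$ from above at $0$, with Hessian $M$ there. By homogeneity, $u(x)\leq\frac12\langle Mx,x\rangle$ for all $x$. For some $s\geq0$, the form $\frac12\langle(M-sI)x,x\rangle$ touches $u$ from above at a point $x_0\in\mathbb S^3$. Hence $F(M)\geq F(M-sI)\geq F(D^2u(x_0))=0$. The argument from below is the same.
\end{proof}

\noindent\textbf{Remark.} The example is not isolated. By the difference quotient argument in the case $z'=z$, hyperbolicity on $\mathbb S^3$ is an open condition in $C^3(\mathbb S^3)$. So every analytic degree 2 homogeneous function that is $C^3$ close to $u$ on the sphere also solves an analytic uniformly elliptic equation.

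\begin{proof}[Proof of Corollary \ref{sharp}]
In view of Theorem \ref{main}, we only need to recall why there are no examples for $n\leq3$. Each derivative $u_e$ is homogeneous of degree 1 and solves $F_{ij}(D^2u)\,\partial_{ij}u_e=0$ away from the origin. If $n\leq2$, then $D^2u_e$ has rank at most one, so it vanishes. Thus $D^2u$ is locally constant, and it is constant by connectedness for $n=2$ and by monotonicity of $F$ for $n=1$.

If $n=3$, then $|D^2u_e|\leq C/|x|$, so $u_e\in W^{2,2}_{loc}(\re^3)$. By \cite[Theorem 1.1]{HNY}, every degree 1 homogeneous strong solution in $W^{2,2}_{loc}(\re^3)$ of a linear uniformly elliptic equation $a_{ij}(x)\partial_{ij}w=0$ is linear. Hence $u$ is quadratic.
\end{proof}

\section{Proof of Theorem \ref{entire}}

The singular solution forces the continuity method to break down, and a standard blow-up at the breakdown gives an entire solution. To keep the Hessian bounded, we first make the operator linear at infinity, in the spirit of Krylov's truncation \cite{K}. The linear theory used below is in \cite[Chapters 6 and 9]{GT}.

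\begin{proof}[Proof of Theorem \ref{entire}]
Let $u$ and $F$ be as in Theorem \ref{main}, and let $\Sigma=D^2u(\mathbb S^3)$. Choose a bounded smooth function $\beta$ on $\re$ with $0\leq\beta'\leq1$ and $\beta(\tr H)=\tr H$ for $H\in\Sigma$. Choose $\psi\in C_c^\infty(\sym(4))$ with $0\leq\psi\leq1$ and $\psi=1$ near $0$. Set
\[
G(M)=\psi(M/R)\,\beta\left(\tr M-F(M)\right).
\]
For $0\leq\tau\leq1$,
\[
I-\tau DG=(1-\tau\psi\beta')\,I+\tau\psi\beta'\,DF+O(1/R).
\]
Fix $R$ large. Then $G$ has compact support, the operators $\tr M-\tau G(M)$ are uniformly elliptic with constants independent of $\tau$, and $\Delta u=G(D^2u)$ away from the origin.

Take $\chi\in C_c^\infty(B_1)$ with $0\leq\chi\leq1$ and $\chi=1$ near $0$, and let $f=(1-\chi)\Delta u$, a smooth function. Consider
\begin{equation}
\Delta w-s\chi(x)\,G(D^2w)=f\ \text{ in }B_2,\qquad w=u\ \text{ on }\partial B_2. \label{Econt}
\end{equation}
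Let $J$ be the set of $s\in[0,1]$ for which \eqref{Econt} has a solution $w_s\in C^{2,1/2}(\overline{B_2})$. Such solutions are smooth by Schauder theory. The set $J$ contains $0$, and it is relatively open by the implicit function theorem. It does not contain $1$. Indeed, $u\in W^{2,\infty}(B_2)$ solves \eqref{Econt} with $s=1$ almost everywhere. The Alexandrov maximum principle, applied to $w_1-u$, would give $w_1=u$, whereas $u\notin C^2$. Therefore $J$ is not closed.

Next we bound the Hessians, uniformly for $s\in J$. The function $w_s-w_0$ has uniformly bounded Laplacian, vanishes on $\partial B_2$, and is harmonic outside $\supp\chi$. So it is uniformly bounded, and its derivatives up to order three are uniformly bounded on $\overline{B_2}\setminus B_1$. It is also harmonic in the open set
\[
\Omega_s=\{x\in B_2:D^2w_s(x)\notin\supp G\}.
\]
Thus $|D^2(w_s-w_0)|^2$ is subharmonic in $\Omega_s$. It is uniformly bounded on $\overline{B_2}\setminus\Omega_s$, because $\supp G$ is compact. The maximum principle gives $|D^2w_s|\leq C$ in $B_2$.

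Since $J$ is not closed, there must be $s_j\in J$ with $K_j=\max_{\overline{B_2}}|D^3w_{s_j}|\to\infty$. For large $j$ the maximum is attained at some $x_j\in B_1$. On $B_{K_j}$ define
\[
\tilde w_j(x)=K_j^2\left[w_{s_j}(x_j+x/K_j)-w_{s_j}(x_j)-Dw_{s_j}(x_j)\cdot x/K_j\right].
\]
Then $|D^2\tilde w_j|\leq C$ and $|D^3\tilde w_j|\leq1=|D^3\tilde w_j(0)|$. Schauder estimates for the differentiated equation give uniform local $C^{3,1/2}$ bounds. Along a subsequence, $s_j\to s_*$, $x_j\to x_*$, and $\tilde w_j\to w$ in $C^3_{loc}(\re^4)$. The limit solves
\[
\Delta w-s_*\chi(x_*)\,G(D^2w)-f(x_*)=0\quad\text{on }\re^4,
\]
which is a smooth uniformly elliptic equation of the form \eqref{EF}. Hence $w$ is smooth. Its Hessian is bounded, and $|D^3w(0)|=1$.
\end{proof}

\section{Appendix}

Since Theorem \ref{main} contradicts a published theorem, we indicate a gap in the proof of that theorem. The numbering is that of the version arXiv:1201.1022 of \cite{NV2}. Nothing above depends on this discussion.

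For $x\in\mathbb S^3$, that proof considers the set $A_x$ of pairs of distinct unit vectors $(a,b)$ for which $u_{ab}$ attains its maximum at $x$. By homogeneity, $D^3u(x)$ defines a cubic form $\mathcal C$ on the three dimensional space $\re^4/\re x$. Each pair in $A_x$ satisfies
\begin{equation}
\partial_a\partial_b\,\mathcal C\equiv0. \label{Epair}
\end{equation}
The argument proceeds by counting dimensions. In its final case, 4b, the set $A_x$ has dimension three and both of its projections to $\mathbb S^3$ have dimension two. There \cite[Lemma 4]{NV2} is invoked to conclude that $\mathcal C$ depends on only two variables.

That lemma assumes \eqref{Epair} for \emph{all} distinct $a,b$ on a curve, which is a two parameter family of pairs modulo $x$. Case 4b supplies only a one parameter family of pairs modulo $x$. The other two dimensions of $A_x$ may come from adding multiples of $x$ to $a$ and to $b$, which does not affect \eqref{Epair}. A one parameter family is not enough. For example, the harmonic cubic $\mathcal C=y_1y_2y_3$ is not a function of two variables in any linear coordinates, yet it satisfies \eqref{Epair} for
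\[
a=(\cos\tau,\sin\tau,0),\qquad b=(\cos\tau,-\sin\tau,0),\qquad\tau\in\re.
\]
Adding multiples of $x$ and normalizing turns these into a three dimensional set of pairs with two dimensional projections, exactly as in case 4b. So that case is not excluded.

\end{document}
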